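\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Spectrum is rational for self-similar measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spectral self-similar measures on $\R$ with one contraction
ratio and arbitrary real digits. We show that, after an affine change
of variable, the digits are integers, the ratio is the reciprocal of an
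integer, and every spectrum is rational. This settles the arithmetic
part of a conjecture of {\L}aba and Wang. We then obtain a finite
criterion that is necessary and sufficient for such a measure to be
spectral. The commensurability of the digits is proved for all spectral
infinite convolutions of finitely supported measures.
\end{abstract}
\maketitle

\section{Introduction}

Let $\mu$ be a compactly supported probability measure on $\R$. Put
$$e(t)=e^{2\pi i t},\qquad e_\lambda(x)=e(\lambda x),\qquad
\widehat\mu(\xi)=\int e(\xi x)\,d\mu(x).$$
The measure $\mu$ is called \emph{spectral} if
$\{e_\lambda:\lambda\in\Lambda\}$ is an orthonormal basis of $L^2(\mu)$
for some $\Lambda\subset\R$, and $\Lambda$ is then a \emph{spectrum} of
$\mu$. A set is spectral if normalized Lebesgue measure on it is
spectral.
\medskip

Fuglede \cite{Fug} conjectured that the spectral sets are exactly the
translational tiles. This fails in higher dimensions \cite{T,Z}. On the
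line, much of the work on the conjecture has aimed to show that
spectrality forces arithmetic structure. Bose and Madan \cite{BM} proved
that every spectrum of a finite union of intervals is periodic, and used
this to reduce such sets to unions of equal intervals with rational
endpoints. Iosevich and Kolountzakis \cite{IK} extended periodicity to
bounded measurable sets. Recently Fu and Song \cite{FS} proved that the
spectra are rational after normalization; see also Li and Shi \cite{LS}.
\medskip

The same questions arise for the Cantor measures obtained by letting the
number of intervals tend to infinity. Let $b\in\R$ with $|b|>1$, let
$D\subset\R$ be a finite set with at least two elements, and let $p_d>0$
($d\in D$) be weights with sum $1$. The \emph{self-similar measure} of
the maps $x\mapsto(x+d)/b$ is
\begin{equation}\label{ss}
\mu=\nu_1*\nu_2*\cdots,\qquad \nu_k=\sum_{d\in D}p_d\,\delta_{d/b^k}.
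\end{equation}
Jorgensen and Pedersen \cite{JP} found that for $b=4$, $D=\{0,2\}$ and
equal weights this singular measure is spectral. {\L}aba and Wang
\cite{LW} showed more generally that $\mu$ is spectral when the weights
are equal, $b\in\Z$, $D\subset\Z$, and $D$ is a spectral subset of
$\Z/b\Z$. Such data are now called a \emph{Hadamard triple}; see
\cite{DHaL} for higher dimensions. They proposed the following converse.

\begin{conjecture}[{\L}aba and Wang \cite{LW}]\label{conj}
If the measure \eqref{ss} is spectral, then
\begin{enumerate}[(a)]
\item $b$ is an integer,
\item the weights are equal, and
\item some affine image of $D$ is contained in $\Z$.
\end{enumerate}
\end{conjecture}

The original statement adds that this affine image tiles $\Z/b\Z$. That
clause is known to be false: $b=4$ and $D=\{0,1,8,9\}$ give the spectral
set $[0,1]\cup[2,3]$. An and Lai \cite{AL} introduced product-form
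Hadamard triples, a sufficient condition that covers such examples.
\medskip

Part (b) was proved by Dutkay and Lai \cite{DL} in the absence of
overlaps and by Deng and Chen \cite{DC} in general. Part (a) was proved
by Dai \cite{Dai} for two digits, by Dai, He and Lau \cite{DHL} for
consecutive digits, and by An and Wang \cite{AW} when the zeros of
$\sum p_d\,e(d\xi)$ lie in a lattice. Very recently Lu \cite{Lu} proved
an integrality theorem for $b$, working with the periodic zero set of
this function. For incommensurable digits that zero set need not be
periodic and is poorly understood. To our knowledge, part (c) and a
classification of the spectral measures \eqref{ss} were available only
for special families, such as sets of four digits \cite{AHL}.
\medskip

In this paper we prove Conjecture \ref{conj}, show that all spectra are
rational, and classify the spectral measures \eqref{ss}. We claim no
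novelty for (b), or for (a) when the digits are integers, but the proofs
below include these cases.

Call $D$ \emph{normalized} if $0\in D\subset\Z$ and $\gcd D=1$. For such
$D$ let $P_D(z)=\sum_{d\in D}z^d$, and let $q$ be the least common
multiple of the orders of the roots of unity at which $P_D$ vanishes
($q=1$ if there are none). An affine change of $D$ produces an affine
change of $\mu$, so it does not affect spectrality.

\begin{theorem}\label{main}
Suppose that the measure \eqref{ss} is spectral. Then $b\in\Z$, the
weights are equal, and some affine image of $D$ is normalized. If $D$ is
normalized, then every spectrum containing $0$ lies in $\frac1q\Z$.
\end{theorem}

The main idea is to regard a spectrum as a basis of product vectors in
an infinite tensor product. The frequencies needed to expand a very late
digit turn out to be, for the most part, exact periods of the early
digits. This does not use self-similarity, and in Section 2 we prove the
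following.

\begin{theorem}\label{conv}
Let $\nu_k$ be probability measures with finite supports $D_k\subset\R$,
where $\#D_k\ge2$ and $\sum_k\max_{d\in D_k}|d|<\infty$. Suppose that
$\nu_1*\nu_2*\cdots$ has a spectrum $\Lambda$ containing $0$. Then each
$\nu_k$ is uniform on $D_k$, and for every $K$ there is a nonzero
$\lambda\in\Lambda$ with
$$\lambda\,(D_j-D_j)\subset\Z\qquad(1\le j\le K).$$
In particular, all the sets $D_k-D_k$ lie in a single line $\alpha\Q$.
\end{theorem}

Theorem \ref{main} is proved in Section 3. As we shall see there, the
sign of $b$ is immaterial. So it remains to classify the measures
$\mu_{N,D}$ with $b=N\ge2$ an integer, $D$ normalized, and equal
weights. Write $q=q_0q_1$, where $q_1$ is the largest divisor of $q$
that is prime to $N$. Let $L$ be the least positive integer with
$q_0\mid N^L$. For $\gamma\in\R$ define $e_\gamma^{[k]}\in L^2(D^k)$ by
$$e_\gamma^{[k]}(d_1,\dots,d_k)=e\Big(\gamma\sum_{j=1}^k d_jN^{-j}\Big).$$
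For $k\ge L$, call a finite set $\Gamma\subset\Q$ a \emph{$k$-section}
if the vectors $e_\gamma^{[k]}$, $\gamma\in\Gamma$, span $L^2(D^k)$ and
$$e_\gamma^{[k]}\perp e_{\gamma'}^{[k]}\qquad\text{whenever }
\gamma,\gamma'\in\Gamma,\quad\gamma-\gamma'\notin N^{k-L}\Z.$$
This is the Hadamard condition with a delay of $L$ digits. In Section 4
we prove the following structure theorem.

\begin{theorem}\label{structure}
The following are equivalent.
\begin{enumerate}[(i)]
\item $\mu_{N,D}$ is spectral.
\item A $k$-section exists for every $k\ge q_1+L$.
\item A $k$-section exists for $k=q_1+L+2^{N^L}$.
\end{enumerate}
In particular, there is an algorithm that decides from $N$ and $D$
whether $\mu_{N,D}$ is spectral.
\end{theorem}

When $N$ is a prime power, the criterion becomes a simple condition on
the cyclotomic factors of $P_D$ (Corollary \ref{pp}).

\section{The product geometry of the spectrum}

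Let $\mu=\nu_1*\nu_2*\cdots$ and $\Lambda\ni0$ be as in Theorem
\ref{conv}. Translating each $\nu_k$ only translates $\mu$, so in this
section we assume that every $\nu_k$ has mean zero. The numbers
$r_k=\max_{d\in D_k}|d|$ are still summable.

\subsection{Embedding $\Lambda$ in a tensor product}
Let $H=L^2(\prod_k\nu_k)$, let $X_k$ be the $k$th coordinate, and put
$X=\sum_kX_k$. Since $X$ has law $\mu$, we identify $L^2(\mu)$ with the
subspace of $H$ consisting of the functions of $X$. Then
$$e_\lambda=\prod_k e(\lambda X_k),\qquad
\ip{e_\lambda}{e_{\lambda'}}=\prod_k\widehat\nu_k(\lambda-\lambda').$$
We say that $\lambda$ and $\lambda'$ are \emph{orthogonal at level $k$}
if $\widehat\nu_k(\lambda-\lambda')=0$. Since
$|1-\widehat\nu_k(\xi)|\le2\pi|\xi|r_k$, the last product vanishes only
if one of its factors does. Hence any two distinct points of $\Lambda$
are orthogonal at some level. Define the pairwise disjoint sets
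$$\Lambda_k=\{\lambda\in\Lambda:\ \lambda\text{ and }0
\text{ are orthogonal at level $k$ and at no other level}\}.$$

\begin{proposition}\label{basis}
\begin{enumerate}[(a)]
\item $\{e_\lambda:\lambda\in\Lambda\}$ is an orthonormal basis of $H$.
\item Every function of $X_k$ with mean zero lies in the closed span of
$\{e_\lambda:\lambda\in\Lambda_k\}$.
\item The functions $e(\lambda X_k)$, $\lambda\in\Lambda_k$, span the
space of functions of $X_k$ with mean zero.
\item $\nu_k$ is uniform on $D_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\varphi$ is a function of $X_k$, then
\begin{equation}\label{coef}
\ip{\varphi}{e_\lambda}=\ip{\varphi}{e(\lambda X_k)}
\prod_{j\ne k}\overline{\widehat\nu_j(\lambda)}.
\end{equation}
If $\varphi$ has mean zero and $\lambda\in\Lambda$, this vanishes unless
$\lambda\in\Lambda_k$. Parseval's identity for $X\in L^2(\mu)$ therefore
reads
$$\sum_k\|X_k\|^2=\|X\|^2
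=\sum_k\sum_{\lambda\in\Lambda_k}|\ip{X_k}{e_\lambda}|^2.$$
By Bessel's inequality the $k$th inner sum is at most $\|X_k\|^2$, so
equality holds for every $k$. Thus $X_k\in L^2(\mu)$, that is, $X_k$ is
almost surely a function of $X$. It follows that $H=L^2(\mu)$, which is
(a). Part (b) now follows from \eqref{coef}.

The functions in (c) have mean zero. By \eqref{coef} and (b), a function
of $X_k$ with mean zero that is orthogonal to all of them vanishes. This
proves (c).

Finally, let $\varphi$ be the indicator of $\{X_k=d\}$ and let
$p=\nu_k(\{d\})$. Parseval's identity and \eqref{coef} give
$p=p^2\sum_{\lambda\in\Lambda}\prod_{j\ne k}|\widehat\nu_j(\lambda)|^2$.
So $p$ does not depend on $d$.
\end{proof}

\subsection{Periods in $\Lambda$}
Put $\Phi_k=X_k/\|X_k\|$. By Proposition \ref{basis},
$$w_k(\lambda)=|\ip{\Phi_k}{e_\lambda}|^2$$
defines a probability measure $w_k$ on $\Lambda_k$. The next lemma is
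central to the paper. It says that for large $k$ most points of
$\Lambda_k$ inherit an exact orthogonality relation from the point $0$.

\begin{lemma}\label{inherit}
Let $j\ge1$ and $\delta\in\Lambda_j$. Then
$$\lim_{k\to\infty}
w_k\{\lambda\in\Lambda_k:\widehat\nu_j(\lambda-\delta)=0\}=1.$$
\end{lemma}

\begin{proof}
For any nonzero $\tau\in\Lambda$ put
$$\psi_{k,\tau}=\frac{e(\tau X_k)-\widehat\nu_k(\tau)}
{2\pi i\tau\|X_k\|},\qquad
E(k,\tau)=\{\lambda\in\Lambda_k:\widehat\nu_k(\lambda-\tau)=0\}.$$
We have $|e(\tau x)-1-2\pi i\tau x|\le2\pi^2\tau^2x^2$, and subtracting
the mean does not increase an $L^2$ norm. Hence
$\|\Phi_k-\psi_{k,\tau}\|\le\pi|\tau|r_k$. For $\lambda\in E(k,\tau)$
the function $e(\lambda X_k)$ is orthogonal to $1$ and to $e(\tau X_k)$,
and so to $\psi_{k,\tau}$. Thus, if $g\in H$ does not depend on $X_k$,
Bessel's inequality gives
\begin{equation}\label{exc}
\sum_{\lambda\in E(k,\tau)}|\ip{\Phi_kg}{e_\lambda}|^2
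\le\|(\Phi_k-\psi_{k,\tau})g\|^2\le(\pi|\tau|r_k)^2\|g\|^2.
\end{equation}

Let $\Pi_k$ be the orthogonal projection onto the closed span of
$\{e_\lambda:\lambda\in\Lambda_k\}$. Define $T_k:H\to H$ by first
averaging over $X_k$ and then multiplying by $\Phi_k$. Then
$\|T_k\|\le1$ and $\Pi_kT_k1=\Phi_k$. We claim that
\begin{equation}\label{limit}
\|\Pi_kT_kg-\ip g1\Phi_k\|\longrightarrow0\qquad
\text{for every }g\in H.
\end{equation}
By Proposition \ref{basis}(a) it is enough to check this for $g=e_\tau$
with $0\ne\tau\in\Lambda$. Take $k$ so large that $\tau\notin\Lambda_k$.
A point $\lambda\in\Lambda_k\setminus E(k,\tau)$ is orthogonal to $\tau$
at a level other than $k$, so $\ip{T_ke_\tau}{e_\lambda}=0$. Now
\eqref{exc} gives $\|\Pi_kT_ke_\tau\|\le\pi|\tau|r_k$, and the claim
follows.

Apply \eqref{limit} to $g=\prod_{i\ne j}e(\delta X_i)$. Its mean
$a=\prod_{i\ne j}\widehat\nu_i(\delta)$ is nonzero, because
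$\delta\in\Lambda_j$. For $k>j$, let $F_k$ be the set of
$\lambda\in\Lambda_k$ that are orthogonal to $\delta$ at some level
outside $\{j,k\}$. For such $\lambda$ we have
$\ip{T_kg}{e_\lambda}=0$. Hence
$$|a|^2w_k(F_k)\le\|\Pi_kT_kg-a\Phi_k\|^2\longrightarrow0.$$
Also $w_k(E(k,\delta))\to0$, by \eqref{exc} with $g=1$. Every point of
$\Lambda_k$ outside $F_k\cup E(k,\delta)$ must be orthogonal to $\delta$
at level $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
Uniformity is Proposition \ref{basis}(d). For each $j\le K$ choose a
finite set $S_j\subset\Lambda_j$ such that the functions
$e(\delta X_j)$, $\delta\in S_j$, span the functions of $X_j$ with mean
zero. By Lemma \ref{inherit}, for large $k$ there is a point
$\lambda\in\Lambda_k$ with $\widehat\nu_j(\lambda-\delta)=0$ for all
$j\le K$ and all $\delta\in S_j$. Then $e(\lambda X_j)$ is orthogonal to
every function of $X_j$ with mean zero, so it is constant. This means
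that $\lambda(D_j-D_j)\subset\Z$, and $\lambda\ne0$ since
$\lambda\in\Lambda_k$.
\end{proof}

\subsection{Characters in different cosets of $\Q$}
The following lemma extends the rationality theorem of Fu and Song
\cite{FS} for finite spectral sets from orthogonal bases of characters
to orthogonal sums of subspaces. The use of Galois conjugation for such
questions goes back to Konyagin and {\L}aba \cite{KL}.

\begin{lemma}\label{galois}
Let $A\subset\Z$ be finite, and let $Z_1,\dots,Z_r$ be nonempty subsets
of the unit circle that lie in distinct cosets of the group of roots of
unity. Let $V_i\subset\C^A$ be spanned by the vectors $(z^a)_{a\in A}$,
$z\in Z_i$. If $\C^A$ is the orthogonal sum of $V_1,\dots,V_r$, then
$r=1$.
\end{lemma}

\begin{proof}
Suppose $r\ge2$ and choose $z_i\in Z_i$. After rotating all the sets we
may assume $z_1=1$. Then $\sum_{a\in A}z_2^a=0$, so $z_2$ is a nonzero
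algebraic integer, and it is not a root of unity. By Kronecker's theorem
there is an automorphism $\sigma$ of $\C$ with $|\sigma(z_2)|>1$. Put
$y_i=\sigma(z_i)$.

The orthogonal projection onto $V_i$ has entries $z_i^{a-a'}R_i(a,a')$,
where $R_i$ is the orthogonal projection onto a space spanned by vectors
of roots of unity. The diagonal entries of $R_i$ are nonzero, and all
its entries lie in a cyclotomic field. On that field $\sigma$ commutes
with complex conjugation. So $Q_i=\sigma(R_i)$ is a Hermitian idempotent.
Hence it is positive semidefinite, with positive diagonal. The matrices
$$P_i(a,a')=y_i^{a-a'}Q_i(a,a')$$
satisfy $\sum_iP_i=I$ and $P_iP_j=0$ for $i\ne j$.

Let $J$ be the set of indices $i$ at which $|y_i|$ is largest. Note that
$1\notin J$. Put $P=\sum_{i\in J}P_i$ and $P'=\sum_{j\notin J}P_j$. Off
the diagonal $P'=-P$, so $P'(a,a')P(a',a)$ is symmetric in $a$ and $a'$.
Therefore
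\begin{align*}
0=\operatorname{tr}(P'P)
&=\sum_aP'(a,a)P(a,a)+2\sum_{a>a'}P'(a,a')P(a',a)\\
&=\sum_{i\in J}\sum_{j\notin J}\Big[\sum_aM_{ij}(a,a)
+2\sum_{a>a'}M_{ij}(a,a')\rho_{ij}^{\,a-a'}\Big],
\end{align*}
where $M_{ij}(a,a')=Q_j(a,a')Q_i(a',a)$ and $\rho_{ij}=y_j/y_i$. Here
$|\rho_{ij}|<1$. By Schur's product theorem $M_{ij}$ is positive
semidefinite, and its trace is positive. The real part of the bracket is
the Poisson integral
$$\int_0^1\Big(\sum_{a,a'}M_{ij}(a,a')\,e\big((a-a')t\big)\Big)
\frac{1-|\rho_{ij}|^2}{|e(t)-\rho_{ij}|^2}\,dt.$$
The trigonometric polynomial in this integral is nonnegative and has
positive mean. So every bracket has positive real part, which is a
contradiction.
\end{proof}

\section{Proof of rationality of the spectrum}

We now prove Theorem \ref{main}. Let $\mu$ be the measure \eqref{ss},
and let $\Lambda\ni0$ be a spectrum of it.
\medskip

\noindent\textbf{Step 1. The digits are commensurable and $b\in\Q$.}
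By Theorem \ref{conv} with $K=2$, the weights are equal, and there is
$\lambda\ne0$ for which $\lambda(D-D)/b$ and $\lambda(D-D)/b^2$ both lie
in $\Z$. Hence some affine image of $D$ is normalized, and $b$ is
rational. From now on $D$ is normalized and $n=\#D$. Put
$$m(x)=\frac1nP_D(e(x)),\qquad\text{so that}\qquad
\widehat\mu(\xi)=\prod_{k\ge1}m(\xi/b^k).$$
The function $m$ has period $1$ and finitely many zeros modulo $1$. Its
rational zeros lie in $\frac1q\Z$, and $|m(x)|<1$ for $x\notin\Z$.

A set $\Lambda$ is a spectrum exactly when
$\sum_{\lambda\in\Lambda}|\widehat\mu(\xi-\lambda)|^2=1$ for all $\xi$
\cite{JP}. Since $|m|$ is even, replacing $b$ by $-b$ changes neither
$|\widehat\mu|$ nor the spectra. So we may write $b=P/Q$ with coprime
integers $P>Q\ge1$.

We identify $H$ with $L^2(D^\N)$. The centring used in Section 2 changed
each $e_\lambda$ only by a unimodular constant, and we drop it. For each
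$j$ we have $H=L^2(D^j)\otimes H_{>j}$, where the last factor is a copy
of $H$, and
$$e_\lambda=e_\lambda^{[j]}\otimes e_{\lambda/b^j}.$$
Here $e_\lambda^{[j]}$ is defined as in Section 1, with $b$ in place of
$N$.
\medskip

\noindent\textbf{Step 2. The spectrum is rational.}
Let $z_1,\dots,z_s$ represent the irrational zeros of $m$ modulo $1$. If
$\lambda,\lambda'\in\Lambda$ are orthogonal at level $k$ and
$\lambda-\lambda'\notin\Q$, then
\begin{equation}\label{irr}
\lambda-\lambda'\in b^kz_i+\Q\qquad\text{for some }i.
\end{equation}

We first show that $\Lambda$ meets only finitely many cosets of $\Q$,
using Ramsey's theorem as in \cite{Lu}. Otherwise, take infinitely many
points of $\Lambda$ in distinct cosets and colour each pair by an index
$i$ from \eqref{irr}. We obtain points $\lambda_1,\lambda_2,\dots$ in
distinct cosets and one irrational number $z$ such that
$$\lambda_u-\lambda_v\in b^{k(u,v)}z+\Q\qquad(u>v).$$
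Then $b^{k(u,1)}-b^{k(u,2)}=b^{k(2,1)}$ for $u>2$. This forces
$b^{k(u,1)}(1-1/b)\le b^{k(2,1)}$, so $k(u,1)$ is bounded. Two of the
$\lambda_u$ then lie in the same coset, a contradiction.

For a given pair of distinct cosets and a given $i$, at most one $k$
satisfies \eqref{irr}. So there is $K$ such that points of $\Lambda$ in
different cosets are orthogonal at some level $\le K$. For each coset
that meets $\Lambda$, take the span of the corresponding vectors
$e_\lambda^{[K]}$. These spaces are mutually orthogonal, and their sum
is $L^2(D^K)$ by Proposition \ref{basis}(a). In particular, the map
$$(d_1,\dots,d_K)\mapsto P^K\sum_{j\le K}d_jb^{-j}$$
is a bijection of $D^K$ onto a set $A\subset\Z$. It turns
$e_\lambda^{[K]}$ into $(z^a)_{a\in A}$ with $z=e(\lambda/P^K)$. By Lemma
\ref{galois} there is only one coset. Hence $\Lambda\subset\Q$.
\medskip

\noindent\textbf{Step 3. The number $b$ is an integer.}
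By Step 2, if $\lambda,\lambda'\in\Lambda$ are orthogonal at level $k$,
then
\begin{equation}\label{level}
\lambda-\lambda'\in\frac{P^k}{qQ^k}\,\Z.
\end{equation}
Fix a nonzero $\lambda_1\in\Lambda$ and a prime $\ell\mid P$, and let
$v_\ell$ be the $\ell$-adic valuation. If $\lambda\in\Lambda$ is
orthogonal to $0$ at level $k$ and to $\lambda_1$ at level $k'$, then
\eqref{level} gives $\min(k,k')\le v_\ell(\lambda_1)+v_\ell(q)$. Using
\eqref{level} again, we find $\Lambda\subset\frac1{q'}\Z$ for some
integer $q'$. Consequently, for a pair orthogonal at level $k$, the
integer $qq'(\lambda-\lambda')$ is divisible by $P^k$. So there is an
integer $C$ such that
\begin{equation}\label{far}
|\lambda-\lambda'|\ge2P^{k-C}\qquad\text{if }\lambda,\lambda'\in\Lambda
\text{ are orthogonal at level }k.
\end{equation}

Suppose now that $Q\ge2$. We follow the approach of \cite{Dai,DHL},
which plays the sparseness \eqref{far} against the decay of
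$\widehat\mu$. We claim that for some $c>0$ and all large $|x|$,
\begin{equation}\label{decay}
|\widehat\mu(x)|^2\le(\log|x|)^{-c}.
\end{equation}
Put $x_j=x/b^j$. Call $j$ \emph{close} if $x_j$ is within $1/(2P+2Q)$ of
an integer $n_j$. For all other $j$ we have $|m(x_j)|\le\theta_0$, where
$\theta_0<1$ is a constant. If $j$ and $j+1$ are close, then
$Qx_j=Px_{j+1}$ gives $Qn_j=Pn_{j+1}$. Hence, if $j,\dots,j+u$ are all
close and $|x_j|\ge1$, then $P^u$ divides $n_j\ne0$, and so
$P^u\le2|x_j|$. Thus some $j'$ with $j\le j'\le j+\log_P(2|x_j|)+1$ is
not close. When $|x_j|$ is large, this $j'$ satisfies
$$\log|x_{j'+1}|\ge\kappa\log|x_j|,\qquad
\kappa=\tfrac12\Big(1-\frac{\log b}{\log P}\Big)>0.$$
Iterating, we find at least a constant multiple of $\log\log|x|$ indices
that are not close. This proves \eqref{decay}.

Choose $\theta\in(0,1)$ with $P^\theta>b$, and let $k$ be large. For
$t\ge k-C$ put
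$$S_t=\{\lambda\in\Lambda_k:P^{\theta t}<|\lambda|\le P^t\},\qquad
j=\lfloor t\rfloor+C\ge k.$$
By \eqref{far}, the vectors $e_\lambda^{[j]}$, $\lambda\in S_t$, are
orthonormal. Also $|\lambda|/b^j\ge b^{-C}(P^\theta/b)^t$ on $S_t$.
Bessel's inequality and \eqref{decay} give
$$w_k(S_t)=\sum_{\lambda\in S_t}|\ip{\Phi_k}{e_\lambda^{[j]}}|^2\,
|\widehat\mu(\lambda/b^j)|^2\le C'\,t^{-c},$$
with $C'$ independent of $k$ and $t$. By \eqref{far}, the sets $S_t$
with $t=(k-C)\theta^{-i}$, $i\ge1$, cover $\Lambda_k$. Hence
$$1=w_k(\Lambda_k)\le C'(k-C)^{-c}\sum_{i\ge1}\theta^{ic},$$
which is false for large $k$. So $Q=1$, and \eqref{level} gives
$\Lambda\subset\frac1q\Z$. This proves Theorem \ref{main}. \qed

\section{Proof of the structure theorem}

Now $\mu=\mu_{N,D}$, and we keep the notation of Section 3 with $b=N$.
We do not assume that $\mu$ is spectral, so $L^2(\mu)$ may be a proper
subspace of $H=L^2(D^\N)$.

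The difference of two points of a $k$-section lies either in
$N^{k-L}\Z$ or in $\frac{N^j}q\Z$ for some $1\le j\le k$. So after a
translation the section lies in $\frac1q\Z$. Moreover, its points matter
only modulo $N^k$. Condition (iii) of Theorem \ref{structure} is
therefore a finite computation in a cyclotomic field, which gives the
last assertion of that theorem.

\subsection{Residue classes in the spectrum}

\begin{lemma}\label{separate}
Let $\Gamma\subset\frac1q\Z$ be a spectrum of $\mu$ or a $k$-section.
Let $i\ge q_1$, and in the second case assume that $i+L\le k$. If
$\gamma,\gamma'\in\Gamma$ and $\gamma-\gamma'\notin N^i\Z$, then
$e_\gamma^{[i+L]}\perp e_{\gamma'}^{[i+L]}$.
\end{lemma}

\begin{proof}
Put $j=i+L$. In the first case we work with the vectors $e_\gamma$ in
$H$, and in the second with the vectors $e_\gamma^{[k]}$ in $L^2(D^k)$.
Write the ambient space as $L^2(D^j)\otimes W$. In both cases the
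vectors have dense span, and points that are incongruent modulo $N^i$
give orthogonal vectors. For $\Gamma'\subset\Gamma$, let $E(\Gamma')$ be
the closed span of the corresponding vectors, and let $V(\Gamma')$ be
the span of the $e_\gamma^{[j]}$, $\gamma\in\Gamma'$. Clearly
$E(\Gamma')\subset V(\Gamma')\otimes W$.

Let $G=\frac{N^i}{q_1}\Z$. This group contains $N^i\Z$, and it contains
$\frac{N^l}q\Z$ for every $l\ge j$. So points of $\Gamma$ in different
cosets of $G$ are orthogonal at a level below $j$. The spaces
$V(\mathcal C)$, where $\mathcal C$ runs over the classes of $\Gamma$
modulo $G$, are therefore mutually orthogonal. By completeness,
$E(\mathcal C)=V(\mathcal C)\otimes W$.

Split $\mathcal C$ into its classes $\mathcal C_1,\dots,\mathcal C_r$
modulo $N^i$, where $r\le q_1$. On $\mathcal C_s$ the vector
$e_\gamma^{[i]}$ is a fixed product vector $u_s$. If $\gamma$ and
$\gamma'$ lie in different classes, then $(\gamma-\gamma')/N^l\notin\Z$
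for all $l\le i$, because $q_1$ is prime to $N$. As $D$ is normalized,
the $l$th factors of $u_1,\dots,u_r$ are pairwise non-proportional for
every $l\le i$. Since $i\ge r$, for each $s$ there is a product
functional that is nonzero on $u_s$ and kills every other $u_{s'}$: use
the $s'$th factor to kill $u_{s'}$. So the $u_s$ are linearly
independent, and the sum $V(\mathcal C)=\sum_sV(\mathcal C_s)$ is
direct.

Now the spaces $E(\mathcal C_s)\subset V(\mathcal C_s)\otimes W$ add up
to $V(\mathcal C)\otimes W$, so
$E(\mathcal C_s)=V(\mathcal C_s)\otimes W$ for each $s$. The
$E(\mathcal C_s)$ are mutually orthogonal, and hence so are the
$V(\mathcal C_s)$.
\end{proof}

This proves that (i) implies (ii). Indeed, by Theorem \ref{main} there
is a spectrum $\Lambda\subset\frac1q\Z$. Choose one point from each of
its residue classes modulo $N^k$. By Proposition \ref{basis}(a) and
Lemma \ref{separate} with $i=k-L$, these points form a $k$-section. That
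(ii) implies (iii) is trivial. It remains to construct a spectrum from
(iii).

\subsection{Blocks}
A \emph{block of depth $i$} is a nonempty set $B\subset\Q$ that lies in
one coset of $N^i\Z$ and is a union of cosets of $N^{i+L}\Z$. Put
$$V(B)=\operatorname{span}\{e_\gamma^{[i+L]}:\gamma\in B\},\qquad
H(B)=V(B)\otimes H_{>i+L},$$
and let $P_B$ be the orthogonal projection onto $H(B)$. Note that
$e_\gamma\in H(B)$ for all $\gamma\in B$. A \emph{splitting} of $B$ is a
finite family of blocks $B_s\subset B$ of depth $i+1$ such that $H(B)$
is the orthogonal sum of the $H(B_s)$, and such that every coset of
$N^{i+L}\Z$ contained in $B$ meets some $B_s$.

Every block of depth $i$ has the form $B=r+N^iB_0$, where
$B_0\subset\Z$ is a block of depth $0$. Then
\begin{equation}\label{scale}
H(B)=e_r\cdot\big(1\otimes H(B_0)\big)\subset L^2(D^i)\otimes H_{>i},
\end{equation}
and the splittings of $B$ correspond to those of $B_0$. There are fewer
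than $2^{N^L}$ possibilities for $B_0$.

Call every block \emph{$0$-good}, and call a block
\emph{$(t+1)$-good} if it has a splitting into $t$-good blocks. The set
of $t$-good blocks $B_0$ decreases with $t$, and it is constant from the
first step at which it fails to decrease. So it is constant for
$t\ge2^{N^L}$. Call a block \emph{good} if it is $2^{N^L}$-good. Then
every good block splits into good blocks.

\begin{lemma}\label{blocks}
\begin{enumerate}[(a)]
\item If (iii) holds, then $H$ is a finite orthogonal sum of spaces
$H(B)$ with $B$ good.
\item If $B$ is good and $\lambda\in B$, then $B$ has a splitting into
good blocks, one of which contains $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\Gamma\subset\frac1q\Z$ be the given $k$-section, and let
$q_1\le i\le k-L$. Each class $\Gamma'$ of $\Gamma$ modulo $N^i$ gives a
block $\Gamma'+N^{i+L}\Z$ of depth $i$. By Lemma \ref{separate}, the
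spaces of these blocks are mutually orthogonal, and their sum is $H$. It
follows that for $i<k-L$ the blocks of depth $i+1$ inside a given block
of depth $i$ form a splitting of it. Since $k-L-q_1=2^{N^L}$, the blocks
of depth $q_1$ are good.

(b) Let $B$ have depth $i$ and take any splitting into good blocks. One
of them contains $\lambda-\tau$ for some $\tau\in N^{i+L}\Z$.
Multiplication by $e_\tau$ is unitary and preserves $H(B)$. So
translating the splitting by $\tau$ gives another splitting of $B$ into
good blocks.
\end{proof}

The next lemma is a version for blocks of the argument with the periodic
zero set in \cite{DHaL}.

\begin{lemma}\label{capture}
There is $c>0$ such that for every good block $B$ and every $\xi\in\R$,
$$\sup_{\lambda\in B}|\ip{e_\xi}{e_\lambda}|^2\ge c\,\|P_Be_\xi\|^2.$$
\end{lemma}

\begin{proof}
By \eqref{scale}, passing from $(B_0,(\xi-r)/N^i)$ to $(B,\xi)$
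multiplies both sides by the same factor. So we may assume that $B$ is
one of the finitely many good blocks of depth $0$ in $\Z$. Then
$P_Be_\xi=w\otimes e_\eta$ with $w\in V(B)$ and $\eta=\xi/N^L$, and
$\ip{e_\xi}{e_\lambda}=\ip{w\otimes e_\eta}{e_\lambda}$ for
$\lambda\in B$. The function
$$(w,\eta)\mapsto\sup_{\lambda\in B}|\ip{w\otimes e_\eta}{e_\lambda}|$$
is lower semicontinuous and has period $1$ in $\eta$. By compactness it
suffices to show that it does not vanish when $\|w\|=1$.

Suppose then that the unit vector $\varphi=w\otimes e_\eta\in H(B)$ is
orthogonal to $e_\lambda$ for all $\lambda\in B$. For $j\ge L$ and
$\lambda\in B$ put
$$\eta_j(\lambda)=\frac{N^L\eta-\lambda}{N^j},\qquad
a_j(\lambda)=\ip{w}{e_\lambda^{[L]}}\prod_{l=L+1}^jm(\eta_l(\lambda)).$$
Then $a_j(\lambda)$ depends only on $\lambda$ modulo $N^j$, and
$\ip{\varphi}{e_\lambda}=a_j(\lambda)\,\widehat\mu(\eta_j(\lambda))$.
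Let
$$\mathcal Z=\{x\in\R:\widehat\mu(x+t)=0\text{ for all }t\in\Z\}.$$
Since $\widehat\mu$ is entire and $\widehat\mu(0)=1$, this set consists
of finitely many cosets of $\Z$, say $M$, and it does not meet $\Z$.
Hence $|m|\le\theta$ on $\mathcal Z$ for some $\theta<1$.

If $a_j(\lambda)\ne0$, then $a_l(\lambda)\ne0$ for $L\le l\le j$. As
$\lambda+N^l\Z\subset B$, it follows that
$\eta_l(\lambda)\in\mathcal Z$ for all these $l$. So $a_j$ is nonzero on
at most $M$ residues modulo $N^j$, and $|a_j|\le\theta^{j-L}$.

Now split $B$ repeatedly into good blocks $B'$ of depth $j-L$. These are
disjoint, since their spaces are orthogonal. The vectors
$e_\lambda^{[j]}$, $\lambda\in B'/N^j\Z$, span $V(B')$, and by
\eqref{scale} their Gram matrix belongs to a finite list that does not
depend on $j$. Also
$a_j(\lambda)=\ip{w\otimes e_\eta^{[j-L]}}{e_\lambda^{[j]}}$. Hence,
with $C$ independent of $j$,
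$$1=\sum_{B'}\|P_{B'}\varphi\|^2
\le C\sum_{B'}\sum_{\lambda\in B'/N^j\Z}|a_j(\lambda)|^2
\le CM\theta^{2(j-L)}.$$
This is false for large $j$.
\end{proof}

\subsection{Construction of a spectrum}
We now complete the proof of Theorem \ref{structure}. Assume (iii). At
each stage we have a finite family of good blocks whose spaces are
mutually orthogonal with sum $H$. We also have a finite set $\Lambda'$
of \emph{marked} points in these blocks, at most one in each block. The
exponentials $e_\lambda$, $\lambda\in\Lambda'$, are then orthonormal. We
start with the family from Lemma \ref{blocks}(a) and with
$\Lambda'=\emptyset$.

Given $\xi\in\R$, suppose that
$$R=1-\sum_{\lambda\in\Lambda'}|\ip{e_\xi}{e_\lambda}|^2$$
is positive. Split the marked blocks repeatedly, using Lemma
\ref{blocks}(b) to keep each marked point inside a block. If
$\lambda\in B$ and $B$ has depth $i$, then
$H(B)\subset e_\lambda^{[i]}\otimes H_{>i}$, and so
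$$\|P_Be_\xi\|\le|\ip{e_\xi^{[i]}}{e_\lambda^{[i]}}|.$$
The right side tends to $|\ip{e_\xi}{e_\lambda}|$ as $i\to\infty$. After
finitely many splittings, the unmarked blocks therefore satisfy
$\sum_B\|P_Be_\xi\|^2\ge R/2$. By Lemma \ref{capture}, we can mark in
each of them a point $\lambda$ with
$|\ip{e_\xi}{e_\lambda}|^2\ge\frac c2\|P_Be_\xi\|^2$. This replaces $R$
by a number at most $(1-c/4)R$.

Carry out this step along a sequence of values of $\xi$ in which every
rational number occurs infinitely often, and let $\Lambda$ be the set of
all marked points. Then $\{e_\lambda:\lambda\in\Lambda\}$ is orthonormal
in $L^2(\mu)$, and its closed span contains $e_\xi$ for every
$\xi\in\Q$. These functions have dense span in $L^2(\mu)$, so $\Lambda$
is a spectrum. \qed
\medskip

We end by working out the criterion for prime powers.

\begin{corollary}\label{pp}
Let $N=p^\alpha$ with $p$ prime, and let $S$ be the set of $s\ge1$ such
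that $P_D$ vanishes at the primitive $p^s$th roots of unity. Then
$\mu_{N,D}$ is spectral if and only if $\#D=p^{\#S}$ and the elements of
$S$ are distinct modulo $\alpha$.
\end{corollary}

\begin{proof}
Suppose that $\mu_{N,D}$ is spectral, and take a $k$-section in
$\frac1q\Z$ with $k$ large. Each of its classes modulo $N^{k-L}$ spans a
space of dimension at most $n^L$, so there are at least $n^{k-L}$
classes. Choose one point from each. At least $n^{k-L}/q$ of these
points are congruent modulo $1$. The difference $t$ of two of them is an
integer with $m(t/N^j)=0$ for some $j\le k$. Hence
$v_p(t)=\alpha j-s\in[0,\alpha k)$ for some $s\in S$.

If $S$ meets $r$ residue classes modulo $\alpha$, this allows at most
$kr$ values of $v_p(t)$. A set whose differences are integers with at
most $kr$ distinct $p$-adic valuations has at most $p^{kr}$ elements.
Letting $k\to\infty$ gives $n\le p^r\le p^{\#S}$. On the other hand,
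$p^{\#S}$ divides $P_D(1)=n$, because each cyclotomic polynomial of
order $p^s$ takes the value $p$ at $1$. So equality holds throughout.

Conversely, suppose that the two conditions hold. The set
$T=\{\alpha j-s:1\le j\le k,\ s\in S\}$ has $k\,\#S$ elements, so
$$\Gamma=\Big\{\sum_{v\in T}c_vp^v:\ c_v\in\{0,\dots,p-1\}\Big\}$$
has $n^k$ elements. The difference $t$ of two of them lies in $\Z[1/p]$
and has valuation $\alpha j-s\in T$. So $t/N^j$ has denominator $p^s$
and is a zero of $m$. Thus the vectors $e_\gamma^{[k]}$ form an
orthogonal basis, and $\Gamma$ is a $k$-section for every $k\ge L$.
\end{proof}

\begin{remark}
Two questions are not settled here. The first is whether every spectrum
of a general infinite convolution is rational after normalization.
Theorem \ref{conv} applies to these measures, but Step 2 of Section 3
uses self-similarity. The second is the case of self-similar measures
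with unequal contraction ratios, where $\widehat\mu$ has no product
formula.
\end{remark}

\end{document}
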